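\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dhyp}{d_{\mathrm{hyp}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The hyperbolic circle problem at all points]{A power saving in the hyperbolic circle problem\\ at all points of almost every surface of genus at least nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

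\begin{abstract}
Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be a cocompact Fuchsian group. Its elliptic Eisenstein series are the Dirichlet series of the hyperbolic circle problem, which asks for the number of $\gamma\in\Gamma$ with $2\cosh \dhyp(z,\gamma w)\le X$. Selberg evaluated this number with an error $O(X^{2/3})$. Assuming that the Teichm\"uller space of $\Gamma$ has real dimension at least $48$, we prove that for almost every group in this space the error is $O(X^{2/3-\delta})$ for some $\delta>0$, uniformly for all $z$ and $w$. This includes the diagonal and the elliptic fixed points, and it applies to almost every closed hyperbolic surface of each genus $g\ge 9$. The exceptional surfaces form a set of Hausdorff codimension at least $4(g-8)/7$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Elliptic Eisenstein series}
Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be a cocompact Fuchsian group, acting on the upper half-plane $\HH$. To a point $w\in\HH$, with stabilizer $\Gamma_w$ of order $n_w$, Jorgenson and Kramer attached the elliptic Eisenstein series
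\[
\mathcal{E}^{\mathrm{ell}}_{w}(z,s)=\sum_{\gamma\in\Gamma_w\backslash\Gamma}\sinh\bigl(\dhyp(w,\gamma z)\bigr)^{-s}\qquad(z\notin\Gamma w,\ \Re(s)>1).
\]
Von Pippich \cite{vP} continued this series meromorphically, found its possible poles and their residues, and obtained a Kronecker limit type formula for it. As a Dirichlet series, it belongs to the counting function
\[
N(X;z,w):=\#\{\gamma\in\Gamma\mid 2\cosh \dhyp(z,\gamma w)\le X\}.
\]
Let $\psi_j$ be an orthonormal basis of real-valued Laplace eigenfunctions on $\Gamma\backslash\HH$, with eigenvalues $s_j(1-s_j)$, where $s_j=1/2+it_j$. The poles in $\Re(s)>1/2$ correspond to the main term
\[
M(X;z,w):=\sqrt{\pi}\sum_{1/2<s_j\le1}\frac{\Gamma(s_j-\frac12)}{\Gamma(s_j+1)}\,\psi_j(z)\psi_j(w)\,X^{s_j}.
\]
The size of the remainder $E:=N-M$ governs how far to the left the continued series is represented by its partial sums.

\subsection{The hyperbolic circle problem}
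Selberg proved that $E(X;z,w)=O(X^{2/3})$; see \cite[Theorem 12.1]{Iw}. The bound $O(X^{1/2+\eps})$ is conjectured for all $z$ and $w$, with support from the work of Phillips and Rudnick \cite{PhR} and Chamizo \cite{Ch}. Exponents below $2/3$ were obtained for local averages over $z=w$ by Petridis and Risager \cite{PeR} and Bir\'o \cite{Bi1,Bi2}.

Pointwise improvements are recent. For the modular group and two Heegner points of different discriminants, Chatzakos, Cherubini, Lester, and Risager \cite{CCLR} saved a factor $(\log X)^{1/6}$. Chatzakos and Dimakis \cite{CD} proved the conjectured bound for each $w$ and almost every $z$, and Voskou \cite{Vo} carried their method over to related counting problems. As explained in \cite{CD}, that method gives no information on a prescribed pair of points or on the diagonal. We know of no result in the literature which improves Selberg's bound at all pairs of points, even for a single group.

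\subsection{A power saving at all points}
Suppose that $\Gamma\backslash\HH$ has genus $g_\Gamma$ and $e_\Gamma$ elliptic fixed points. The Teichm\"uller space $\mathcal T$ of $\Gamma$ has real dimension $d=6g_\Gamma-6+2e_\Gamma$. Our main result, Theorem \ref{thm_main}, states that if $d\ge48$, then for almost every group in $\mathcal T$ there is a $\delta>0$ with
\begin{equation}\label{eq_main}
\sup_{z,w\in\HH}|E(X;z,w)|=O\bigl(X^{2/3-\delta}\bigr)\qquad(X\to\infty).
\end{equation}
More precisely, the groups which admit no such $\delta$ form a set of Hausdorff dimension at most
\[
d-\tfrac47\bigl(\lfloor d/6\rfloor-7\bigr).
\]
The statement concerns the whole of $\mathcal T$: the surfaces may have arbitrarily short geodesics and arbitrarily small eigenvalues. On the other hand, $\delta$ depends on the group, the proof exhibits no particular group, and we do not treat groups with cusps or with $d<48$.

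\subsection{The method}
To prove \eqref{eq_main}, one has to show that the sums $\sum_\gamma e^{it\,\dhyp(z,\gamma w)}$, with about $X$ terms and with $t$ near $X^{1/3}$, are smaller than $X^{2/3}$ by a power of $X$. We estimate a high moment of these sums over $\mathcal T$, strongly enough to treat all $z$ and $w$ at once. Averaging over Teichm\"uller space is mentioned in \cite[\S1.3]{CD} as an approach which was tried there without success.

The moment is controlled by the additive relations among the gradients on $\mathcal T$ of the distances $\dhyp(z,\gamma w)$. We express these gradients through a vector field $V$ on the circle at infinity. Such fields are classically known to lie in the Zygmund class (see \cite{GS}), and we study their difference quotients as martingales, following Makarov \cite{Ma}. The central step is an essentially optimal bound for an oscillatory matrix whose phase is built from $V$, so that integration by parts is unavailable. We prove it by an induction on scales modelled on the version of Dolgopyat's method due to Dyatlov and Jin \cite{DJ}. A sparse set of group elements has to be left out of this argument. Its contribution is estimated by the Fourier analytic approach to incidences of Falconer \cite{Fa}; compare also \cite{GSW}.

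\subsection{Outline of the article}
Section 2 fixes the notation and collects standard facts. In section 3, we construct $V$ and show that its difference quotients fluctuate at all scales. Section 4 contains the oscillatory estimate, and section 5 the incidence estimate. In section 6, we bound the moments over Teichm\"uller space. In section 7, we deduce the main theorem and return to the elliptic Eisenstein series.

\section{Background material}

\subsection{Basic notation}
For $g\in\mathrm{PSL}_2(\R)$, let $\|g\|^2$ be the sum of the squares of the entries and let $r(g):=\dhyp(i,gi)$, so that $\|g\|^2=2\cosh r(g)$. For $z\in\HH$, let $\sigma_z$ be the upper triangular element with $\sigma_zi=z$. We put
\[
\ell_\gamma:=\log\|\sigma_z^{-1}\gamma\sigma_w\|^2=\log\bigl(2\cosh\dhyp(z,\gamma w)\bigr).
\]
Let $v_y:=(\cos y,\sin y)^t$. If $r(g)>0$, we define $y(g)\in[0,\pi)$ by $gg^tv_{y(g)}=e^{r(g)}v_{y(g)}$. Then $r(g)$ and $2y(g)$ are hyperbolic polar coordinates of the point $gi$, and we call $(r(g),y(g))$ the \emph{coordinates} of this point. We have
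\begin{equation}\label{eq_vec}
|g^{-1}v_y|^2=e^{-r(g)}\cos^2(y-y(g))+e^{r(g)}\sin^2(y-y(g)).
\end{equation}
With $u=y(h)-y(g^{-1})$, the hyperbolic law of cosines reads
\begin{equation}\label{eq_cos}
\|gh\|^2=e^{r(g)+r(h)}\Bigl(\bigl(1+e^{-2r(g)-2r(h)}\bigr)\sin^2u+\bigl(e^{-2r(g)}+e^{-2r(h)}\bigr)\cos^2u\Bigr).
\end{equation}
Throughout, $X$ is large and
\[
\Lambda:=X^{1/7}.
\]
We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ for $A\ll B\ll A$. Constants implied in a conclusion may depend on those implied in the hypotheses.

\subsection{Spectral expansions}
The Selberg transform $h_r(t)$ of the characteristic function of a disc of radius $r\ge1$ satisfies
\[
h_r(t)=2\sqrt{2\pi\sinh r}\;\Re\Bigl(\frac{\Gamma(it)}{\Gamma(\frac32+it)}\,e^{irt}\Bigr)+O\bigl(t^{-5/2}\bigr)\qquad(t\ge1).
\]
Moreover, $h_r(t)\ll re^{r/2}$ for real $t$, and $h_r(t_j)=\sqrt\pi\,\Gamma(s_j-\frac12)\Gamma(s_j+1)^{-1}e^{s_jr}+O(e^{r/2})$ for $1/2<s_j\le 1$. These facts follow from the hypergeometric formula for $h_r$; see \cite[Lemma 2.4 and its proof]{Ch}. The only spectral input we need is the following form of Selberg's argument.

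\begin{lemma}\label{lem_spec}
Let $T\ge1$, and let $\omega$ be a smooth function supported in $|R-\log X|\le3$ with $\|\omega\|_1\ll1$ and $\|\omega'\|_1\ll T$. Then, uniformly in $z$ and $w$,
\[
\int\omega(R)\,E(e^R;z,w)\,dR\ll_\Gamma X^{1/2}\bigl(T^{1/2}+\log X\bigr).
\]
\end{lemma}

\begin{proof}
The integral $\int\omega(R)N(e^R;z,w)\,dR$ is the automorphic kernel of a smooth, compactly supported point-pair invariant. Its spectral expansion \cite[Theorem 7.4]{Iw} is $\sum_jh(t_j)\psi_j(z)\psi_j(w)$, where $h(t)=\int\omega(R)h_r(t)\,dR$ and $2\cosh r=e^R$. The terms with $|t_j|\le1$ give the integral of the main term, up to $O(X^{1/2}\log X)$. For $t\ge1$, an integration by parts gives $h(t)\ll X^{1/2}t^{-3/2}\min(1,T/t)$. We conclude by the Cauchy--Schwarz inequality and the local Weyl law $\sum_{|t_j|\le t}\psi_j(z)^2\ll t^2$ of \cite[Proposition 7.2]{Iw}.
\end{proof}

\subsection{Teichm\"uller space}\label{sub_teich}
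By the work of Weil \cite{We}, $\mathcal T$ is a real-analytic manifold with tangent spaces $H^1(\Gamma,\mathfrak{sl}_2(\R))$. We work in a chart given by a closed ball $U\subset\R^d$ and discrete, faithful, cocompact representations $\iota_\tau$ of $\Gamma$ which are real-analytic in $\tau$ near $U$. Let $U'$ be the concentric ball of half the radius. Countably many such balls $U'$ cover $\mathcal T$. From now on, $\gamma$ stands for $\iota_\tau(\gamma)$, and $\nabla$ is the gradient with respect to $\tau$. We put
\[
c(\gamma):=(\nabla\gamma)\gamma^{-1}\in\mathfrak{sl}_2(\R)^d,\qquad\text{so that}\qquad c(\gamma\gamma')=c(\gamma)+\gamma c(\gamma')\gamma^{-1}.
\]
Since we are in a chart, the cocycle $\xi\cdot c$ is not a coboundary for any $\tau\in U$ and any unit vector $\xi\in\R^d$.

Constants may depend on the chart, but they are uniform in $\tau\in U$ unless we say otherwise. The actions $\iota_\tau$ are conjugate by uniformly bi-Lipschitz maps which move $i$ by a bounded distance. Hence there is a $D$ such that the disc $\cK$ of radius $D$ about $i$ meets every orbit, for every $\tau\in U$. Further, there is a finite set $S\subset\Gamma$ containing all $\gamma$ with $r(\gamma)\le2D+1$ for some $\tau\in U$. We always assume $z,w\in\cK$.

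A unit disc contains $\gamma z$ for $O(1)$ elements $\gamma$. By covering with unit discs, we get in polar coordinates about any point of $\HH$
\begin{equation}\label{eq_count}
\#\{\gamma\mid \gamma z\text{ has radius in }[r,r+1]\text{ and angle in a given arc of length }\theta\}\ll1+\theta e^{r}.
\end{equation}
Next, divide the geodesic from $i$ to $\gamma i$ into unit steps, the last one possibly shorter, and choose a point of $\Gamma i$ within distance $D$ of each division point. This gives
\begin{equation}\label{eq_word}
\gamma=\varsigma_1\cdots\varsigma_m,\qquad \varsigma_j\in S,\qquad \|\varsigma_{a+1}\cdots\varsigma_b\|^2\asymp e^{b-a}\quad(0\le a\le b\le m).
\end{equation}
In particular, every $\gamma$ with $|\ell_\gamma-\log X|\le4$ has a factorization
\begin{equation}\label{eq_seven}
\gamma=\gamma_1\cdots\gamma_7,\qquad \|\gamma_{a+1}\cdots\gamma_b\|^2\asymp\Lambda^{b-a}\quad(0\le a<b\le7).
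\end{equation}

\begin{lemma}\label{lem_der}
Suppose that $\|\gamma\|^2\ll X$ at $\tau_0\in U$. For $|\tau-\tau_0|\le\Lambda^{-1}$, we have $|\ell_\gamma(\tau)-\ell_\gamma(\tau_0)|\le1$, and the partial derivatives of $\ell_\gamma$ of order $j\ge1$ are $O_j((\log X)^j)$.
\end{lemma}

\begin{proof}
Use \eqref{eq_word} at $\tau_0$, where $m\ll\log X$. For complex $\tau$ near $\tau_0$, write $\iota_\tau(\varsigma_j)=\iota_{\tau_0}(\varsigma_j)+O(|\tau-\tau_0|)$ and multiply out. By \eqref{eq_word}, a term with $l$ error factors has norm $\ll(C|\tau-\tau_0|)^le^{m/2}$ for a constant $C$. Thus
\[
\iota_\tau(\gamma)-\iota_{\tau_0}(\gamma)\ll\bigl((1+C|\tau-\tau_0|)^m-1\bigr)\,\|\iota_{\tau_0}(\gamma)\|.
\]
On a complex ball of radius $\asymp1/\log X$, the function $\ell_\gamma$ is therefore holomorphic and differs from $\ell_\gamma(\tau_0)$ by at most $1$. Cauchy's estimates give the rest.
\end{proof}

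\section{The boundary vector field}

In this section, we describe $\nabla\ell_\gamma$ in terms of a single function on the circle, and we study the local behaviour of that function. For $v\in\R^2$, put $q_\gamma(v):=\det(v,c(\gamma)v)\in\R^d$. The map $Y\mapsto\det(v,Yv)$ identifies $\mathfrak{sl}_2(\R)$ with the space of binary quadratic forms, and the cocycle relation becomes
\begin{equation}\label{eq_coc}
q_{\gamma\gamma'}(v)=q_\gamma(v)+q_{\gamma'}(\gamma^{-1}v).
\end{equation}
Let $I\subset\R$ be an interval of length $|I|\le1$. We say that $\gamma$ is \emph{adapted} to $I$ if $\gamma i$ lies within distance $D$ of the point whose coordinates are $\log(2/|I|)$ and the midpoint of $I$ modulo $\pi$. Such elements exist, and by \eqref{eq_vec} they satisfy
\begin{equation}\label{eq_adapt}
\|\gamma\|^2\asymp|I|^{-1},\qquad |\gamma^{-1}v_y|^2\asymp|I|\quad(y\in I).
\end{equation}

\begin{lemma}\label{lem_V}
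There is an even function $V\colon\R^2\to\R^d$, homogeneous of degree $2$, such that
\begin{equation}\label{eq_V}
|V(v)|\ll|v|^2,\qquad V(v)=q_\gamma(v)+V(\gamma^{-1}v)\quad(\gamma\in\Gamma).
\end{equation}
On every interval $I$, the function $V(y):=V(v_y)$ differs from an affine function by $O(|I|)$.
\end{lemma}

\begin{proof}
By \eqref{eq_word} and \eqref{eq_coc}, we have $q_\gamma(v_y)=\sum_jq_{\varsigma_j}((\varsigma_1\cdots\varsigma_{j-1})^{-1}v_y)$. By \eqref{eq_vec}, the $j$-th term is $\ll e^{-j}+e^j\sin^2(y-y(\gamma))$. Summing over $j$, we find
\begin{equation}\label{eq_q}
|q_\gamma(v)|\ll|v|^2+|\gamma^{-1}v|^2.
\end{equation}
With \eqref{eq_coc}, this gives $|q_\gamma(v)-q_{\gamma'}(v)|\ll|\gamma^{-1}v|^2+|\gamma'^{-1}v|^2$. By \eqref{eq_adapt}, the vector $\gamma^{-1}v$ can be made arbitrarily small. Hence $q_\gamma(v)$ has a limit $V(v)$ as $\gamma^{-1}v\to0$, and \eqref{eq_V} follows.

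For the last assertion, we may assume $|I|\le1$. If $\gamma$ is adapted to $I$, then $V(y)=q_\gamma(v_y)+O(|I|)$ on $I$. The function $q_\gamma(v_y)$ is a trigonometric polynomial of degree $2$, which is $O(|I|^{-1})$ by \eqref{eq_q}. So its second derivative is also $O(|I|^{-1})$, and Taylor's formula applies.
\end{proof}

Let $\cD_a$ be the partition of $[0,\pi)$ into $2^a$ half-open intervals of equal length. For $x\in[x_1,x_2)\in\cD_a$, we set
\[
W_a(x):=\frac{V(x_2)-V(x_1)}{x_2-x_1}.
\]
With respect to normalized Lebesgue measure, $(W_a)$ is a martingale with $W_0=0$. By Lemma \ref{lem_V}, there is a constant $C_0$ with
\begin{equation}\label{eq_W}
|W_{a+1}-W_a|\le C_0,\qquad\frac{V(x)-V(x')}{x-x'}=W_a(x)+O(1)\quad\text{if }|x-x'|\asymp2^{-a}.
\end{equation}
In particular, $V$ has modulus of continuity $O(h\log(1/h))$. We define
\[
J(x,y):=2\cot(y-x)\bigl(V(y)-V(x)\bigr).
\]
This is the derivative of $\log\sin^2(y-x)$ when $x$ and $y$ move with velocities $V(x)$ and $V(y)$.

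To a tuple $(\gamma_1,\dots,\gamma_7)$ with $\|\gamma_j\|^2\asymp\Lambda$, we associate $g_1:=\sigma_z^{-1}\gamma_1$, $g_7:=\gamma_7\sigma_w$, and $g_j:=\gamma_j$ for $2\le j\le6$. We then put
\begin{equation}\label{eq_mu}
x_j:=y(g_j^{-1}),\qquad y_j:=y(g_{j+1}),\qquad \mu(\gamma_1,\dots,\gamma_7):=\sum_{j=1}^7\nabla r(g_j)+\sum_{j=1}^6J(x_j,y_j).
\end{equation}

\begin{lemma}\label{lem_grad}
There is a $c_1>0$ such that every factorization \eqref{eq_seven} satisfies $|\sin(y_j-x_j)|\ge c_1$ for $1\le j\le6$, and
\[
\nabla\ell_\gamma=\mu(\gamma_1,\dots,\gamma_7)+O(\Lambda^{-1}\log X).
\]
\end{lemma}

\begin{proof}
First, let $g=\beta\sigma_{z'}$ with $\beta\in\Gamma$, $z'\in\cK$, and $r=r(g)\ge1$, and put $y=y(g)$. The matrix $B=gg^t$ satisfies $\nabla B=c(\beta)B+Bc(\beta)^t$, and $c(\beta)\ll e^r$ by \eqref{eq_q}. Differentiating the equation $Bv_y=e^rv_y$ and using \eqref{eq_V}, we get
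\begin{equation}\label{eq_dy}
\nabla y=\frac{\det(v_y,(\nabla B)v_y)}{e^r-e^{-r}}=\frac{e^rq_\beta(v_y)+O(1)}{e^r-e^{-r}}=V(y)+O(e^{-r}).
\end{equation}
Now let $h_j:=g_j\cdots g_7$, and apply \eqref{eq_cos} to $h_j=g_jh_{j+1}$. By \eqref{eq_seven}, we have $|\sin(y(h_{j+1})-x_j)|\gg1$. We take the logarithmic derivative of \eqref{eq_cos}. The gradients of the radii are $O(\log X)$ by Lemma \ref{lem_der}, and \eqref{eq_dy} applies to $g_j^{-1}$ and $h_{j+1}$. This yields
\[
\nabla r(h_j)=\nabla r(g_j)+\nabla r(h_{j+1})+J\bigl(x_j,y(h_{j+1})\bigr)+O(\Lambda^{-1}\log X).
\]
We have $v_{y(h_{j+1})}=e^{-r(h_{j+1})/2}h_{j+1}v$ for a unit vector $v$, and so $|g_{j+1}^{-1}v_{y(h_{j+1})}|^2\ll\Lambda^{-1}$. By \eqref{eq_vec}, this means that $y(h_{j+1})=y_j+O(\Lambda^{-1})$ modulo $\pi$. In view of the modulus of continuity of $V$, we may replace $y(h_{j+1})$ by $y_j$. It remains to sum over $j$ and to note that $\nabla\ell_\gamma=\tanh(r(h_1))\nabla r(h_1)$.
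\end{proof}

The next lemma is the point at which we use that $\tau$ is a coordinate on Teichm\"uller space.

\begin{lemma}\label{lem_var}
There are $m_0\in\mathbb N$ and $c_0>0$ such that, for all unit vectors $\xi$, all $a\ge0$, and all $I\in\cD_a$, the mean value of $|\xi\cdot(W_{a+m_0}-W_a)|^2$ over $I$ is at least $c_0$.
\end{lemma}

\begin{proof}
Suppose that the assertion fails for $m_0=2n$ and $c_0=1/n$, for every $n$. Martingale differences are orthogonal, so we may pass to a subinterval $n$ levels further down. We obtain $\tau_n\in U$, unit vectors $\xi_n$, and $I_n\in\cD_{a_n}$ with $a_n\ge n$, such that $|\xi_n\cdot(W_{a_n+n}-W_{a_n})|^2$ has mean value at most $1/n$ on $I_n$.

Let $f_n:=\xi_n\cdot V$, formed at $\tau_n$. By Lemma \ref{lem_V}, this function differs by $O(2^{-n}|I_n|)$ from its piecewise affine interpolation at level $a_n+n$. On $I_n$, the interpolation differs from the chord by at most $n^{-1/2}|I_n|$. The chord has slope $O(a_n)$, so it agrees with $P_n(v_y)$ up to $O(a_n|I_n|^2)$ for some quadratic form $P_n$. Thus $f_n(v_y)=P_n(v_y)+o(|I_n|)$ on $I_n$.

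Let $\beta_n$ be adapted to $I_n$. By \eqref{eq_adapt} and \eqref{eq_V}, there is a quadratic form $Q_n$ with
\[
f_n(v)=Q_n(v)+o(|v|^2)\qquad(v=\beta_n^{-1}v_y,\ y\in I_n).
\]
The direction of $\beta_n^{-1}v_y$ has derivative $|\beta_n^{-1}v_y|^{-2}\asymp|I_n|^{-1}$ with respect to $y$. These directions therefore fill an arc of length $\gg1$, and the forms $Q_n$ are bounded. By the Arzel\`a--Ascoli theorem, we may assume that $\tau_n\to\tau$, $\xi_n\to\xi$, and $f_n\to f$ locally uniformly, where $f$ coincides with a quadratic form on an open cone. At $\tau$, we have $f(v)=\xi\cdot q_\gamma(v)+f(\gamma^{-1}v)$. So $f$ is a quadratic form on each translate of the cone as well. Since $\Gamma$ acts minimally on the projective line, the translates cover it, and by connectedness $f$ is a single quadratic form. Then $\xi\cdot c$ is a coboundary, contrary to subsection \ref{sub_teich}.
\end{proof}

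\begin{lemma}\label{lem_occ}
For $B,\eps>0$, there is a $c>0$ with the following property. For every unit vector $\xi$ and all real numbers $u_0,\dots,u_L$, the set of $x\in[0,\pi)$ for which
\begin{equation}\label{eq_near}
|\xi\cdot W_a(x)-u_a|\le B
\end{equation}
holds for more than $\eps L$ indices $a\le L$ has measure $O_{B,\eps}(e^{-cL})$.
\end{lemma}

\begin{proof}
Extend the sequence $u_a$ arbitrarily. Fix $I\in\cD_b$, and let $x,x'$ be independent and uniformly distributed in $I$. Then $Z_j:=\xi\cdot(W_{b+j}(x)-W_{b+j}(x'))$ is a martingale with $Z_0=0$ and increments bounded by $2C_0$. The function $f(u)=\sqrt{1+u^2}$ is convex, and $f''\gg_B1$ for $|u|\le2B+2C_0m_0$. Taylor's formula and Lemma \ref{lem_var} give
\[
\mathbb P(|Z_j|\le2B)\ll_B\mathbb Ef(Z_{j+m_0})-\mathbb Ef(Z_j).
\]
As $\mathbb Ef(Z_j)\ll1+\sqrt j$, it follows that $\sum_{j<m}\mathbb P(|Z_j|\le2B)\ll_B\sqrt m$. The probability of \eqref{eq_near} for $a=b+j$ is at most $\mathbb P(|Z_j|\le2B)^{1/2}$. Hence the number of $a\in[b,b+m)$ satisfying \eqref{eq_near} has mean value $O_B(m^{3/4})$ on $I$. We fix $m$ so large that this is at most $\eps m/2$. The lemma now follows from Azuma's inequality, applied to these counts for $b=0,m,2m,\dots$, each centered by its conditional expectation with respect to $\cD_b$.
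\end{proof}

\section{An oscillatory estimate}

In this section, we bound matrices with entries $e^{i\lambda\cdot J(x,y)}$, where $\lambda\in\R^d$. We fix a small $\eps>0$, on which constants may depend from now on, and we put $L:=\lfloor\log_2\Lambda\rfloor$.

Let $K$ be a large integer. We put $x,x'\in[0,\pi)$ into the same \emph{class} if they lie in the same interval of $\cD_K$ and if the coordinatewise integer parts of $W_a(x)/K$ and $W_a(x')/K$ agree for all multiples $a\le L$ of $K$. By \eqref{eq_W}, there are at most $2^K(2C_0+3)^{dL/K}$ classes. We fix $K=K(\eps)$ so that this number is $O(\Lambda^\eps)$ and so that $4\pi2^{-K}\le c_1$. For $x,x'$ in the same class, we then have
\begin{equation}\label{eq_class}
W_a(x)=W_a(x')+O(1)\qquad(0\le a\le L).
\end{equation}

\begin{definition}\label{def_reg}
Let $p\in\mathbb N$. A pair $(x,y)\in[0,\pi)^2$ is called \emph{regular} if, for every unit vector $\xi$ and every integer $0\le n\le L$, at most $\eps L$ integers $a\in[0,n]$ satisfy
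\[
\bigl|\xi\cdot\bigl(W_a(x)+W_{n-a}(y)\bigr)\bigr|\le2^p.
\]
\end{definition}

\begin{lemma}\label{lem_irr}
The irregular pairs form a union of squares of $\cD_L\times\cD_L$ of total area $O_p(\Lambda^{-c_2})$, where $c_2=c_2(\eps,p)>0$.
\end{lemma}

\begin{proof}
The functions $W_a$ with $a\le L$ are constant on the intervals of $\cD_L$ and bounded by $C_0L$. After replacing $2^p$ by $2^p+1$, it therefore suffices to consider $O(L^d)$ vectors $\xi$. For fixed $\xi$, $n$, and $y$, we apply Lemma \ref{lem_occ}.
\end{proof}

For a function $h$ defined on a subset of $\R$ and an interval $I$, we put
\[
\|h\|_I:=\sup_x|h(x)|+\sup_{x\ne x'}\frac{|h(x)-h(x')|}{(|x-x'|/|I|)^{3/4}},
\]
where $x$ and $x'$ run through the points of $I$ at which $h$ is defined. This norm is submultiplicative, and it does not increase when $I$ is replaced by a subinterval.

\begin{lemma}\label{lem_orth}
Let $P\in\mathbb N$, and let $\omega_m\ll P$ be real numbers, of which $O(1)$ lie in any unit interval. Let $h_m$ be functions on a common subset of $I$. If $I_1$ runs through the $P$ equal parts of $I$, then
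\[
\frac1P\sum_{I_1}\Bigl\|\sum_me^{i\omega_mx/|I|}h_m(x)\Bigr\|_{I_1}^2\ll\sum_m\|h_m\|_I^2,
\]
with a constant independent of $P$.
\end{lemma}

\begin{proof}
We may assume $I=[0,1]$. Put $H_m:=\|h_m\|_I$ and $H^2:=\sum H_m^2$. We extend $h_m$ to a $2\pi$-periodic function with $C^{3/4}$-norm $O(H_m)$, and we denote its Fej\'er mean of order $P$ by $h_m^\flat$. The difference $h_m-h_m^\flat$ is $O(P^{-3/4}H_m)$ and has $C^{3/4}$-norm $O(H_m)$, so that $\|h_m-h_m^\flat\|_{I_1}\ll P^{-3/4}H_m$. There are $O(P)$ indices $m$, and $\|e^{i\omega_mx}\|_{I_1}\ll1$. These differences thus contribute $O(H)$ to each norm on the left.

Let $f:=\sum_me^{i\omega_mx}h^\flat_m(x)$. The spacing of the $\omega_m$ implies $\int_0^1|\sum_mb_me^{i\omega_mx}|^2dx\ll\sum_m|b_m|^2$ for all $b_m$. Expanding $h_m^\flat$ into its Fourier series, we get for $j=0,1,2$
\[
P^{-j}\|f^{(j)}\|_{L^2(I)}\ll\sum_{l\in\mathbb Z}\Bigl(\sum_m|\widehat h_m(l)|^2\Bigr)^{1/2}\ll\Bigl(\sum_{m,l}(1+|l|)^{5/4}|\widehat h_m(l)|^2\Bigr)^{1/2}\ll H,
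\]
because $C^{3/4}$ embeds into the Sobolev space of order $5/8$. Finally, we sum Sobolev's inequality $\|f\|_{I_1}^2\ll\sum_{j=0}^2P^{1-2j}\int_{I_1}|f^{(j)}|^2$ over $I_1$.
\end{proof}

\begin{proposition}\label{prop_osc}
There is a $p=p(\eps)$ for which the following holds. Let $(x_0,y_0)$ be a regular pair, and suppose that $|\sin(y-x)|\ge c_1/2$ on the product of the classes of $x_0$ and $y_0$. Let $\mathcal X$ and $\mathcal Y$ be finite families of points in these two classes, each with $O(1)$ members in every interval of $\cD_L$. Then, for $|\lambda|\le\Lambda$, the matrix $(e^{i\lambda\cdot J(x,y)})_{x\in\mathcal X,\,y\in\mathcal Y}$ has operator norm
\[
\ll\Lambda^{1+3\eps}(1+|\lambda|)^{-1/2}.
\]
\end{proposition}

\begin{proof}
The norm is trivially $O(\Lambda)$, so we may assume $|\lambda|\ge\Lambda^{3\eps}$. Until $p$ is fixed in the last step, all constants are independent of $p$. We take $p$ large, and $L$ large in terms of $p$. Only intervals meeting $\mathcal X$, respectively $\mathcal Y$, are considered. We write
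\[
\Phi:=\lambda\cdot J,\qquad n:=\lfloor\log_2|\lambda|\rfloor,\qquad\kappa_{a,b}:=\frac{\lambda}{|\lambda|}\cdot\bigl(W_a(x_0)+W_b(y_0)\bigr).
\]

In the first step, we compute the mixed difference $\square:=\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y')$. Differentiating the identity
\[
\frac{\sin(y-x)\sin(y'-x')}{\sin(y-x')\sin(y'-x)}=1+\frac{\sin(x-x')\sin(y-y')}{\sin(y-x')\sin(y'-x)},
\]
with each point moving at the velocity given by $V$, we find for $x\ne x'$ and $y\ne y'$
\[
\square=\frac{\sin(x-x')\sin(y-y')}{\sin(y-x)\sin(y'-x')}\;\lambda\cdot\bigl(J(x,x')+J(y,y')-J(x',y)-J(x,y')\bigr).
\]
Let $\eps L\le a,b\le L$, let $I\in\cD_a$ and $I'\in\cD_b$, and suppose that $x,x'\in\mathcal X\cap I$ and $y,y'\in\mathcal Y\cap I'$. Put $u:=|x-x'|/|I|$. By \eqref{eq_W} and \eqref{eq_class}, we have $J(x,x')=2W_a(x_0)+O(1+\log(1/u))$, and similarly for $J(y,y')$. The other two values of $J$ are bounded. The quotient of sines is $(x-x')(y-y')$ times a factor which is constant on $I\times I'$ up to a relative error $O(2^{-\eps L})$, and $\kappa_{a,b}\ll L$. Therefore
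\begin{equation}\label{eq_box}
\square=\theta\,|\lambda|\,\kappa_{a,b}\,(x-x')(y-y')+O\bigl(|\lambda|2^{-a-b}u^{3/4}\bigr),
\end{equation}
where $\theta\asymp1$ depends only on $I$ and $I'$.

In the second step, we set up the induction. For integers $a$ with $\eps L\le a\le n-\eps L$, put
\[
\beta_a:=1+|\kappa_{a,n-a}|,\qquad b(a):=n-a+\lfloor\log_2\beta_a\rfloor.
\]
Since $\beta_a\ll L$, we have $\eps L\le b(a)\le L$. Moreover, $|\lambda|2^{-a-b(a)}\asymp1/\beta_a$, and $\kappa_{a,b(a)}\ll\beta_a$ by \eqref{eq_W}. Hence \eqref{eq_box} implies
\begin{equation}\label{eq_flat}
\bigl\|e^{i(\Phi(\cdot,y)-\Phi(\cdot,y'))}\bigr\|_I\ll1\qquad(I\in\cD_a,\ I'\in\cD_{b(a)},\ y,y'\in\mathcal Y\cap I').
\end{equation}
Here and below, functions of $x$ are restricted to $\mathcal X$. Let $f\in\ell^2(\mathcal Y)$. We choose a point $y_{I'}\in\mathcal Y\cap I'$ in each dyadic interval $I'$, and we define
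\[
F_{I'}(x):=\sum_{y\in\mathcal Y\cap I'}f(y)\,e^{i(\Phi(x,y)-\Phi(x,y_{I'}))},\qquad
\mathcal Q(a):=2^{-a}\sum_{I\in\cD_a}\,\sum_{I'\in\cD_{b(a)}}\|F_{I'}\|_I^2.
\]

In the third step, we prove that there is a constant $C\ge1$ such that, whenever $a$ and $a+p$ lie in the above range,
\begin{equation}\label{eq_step}
\mathcal Q(a+p)\le C\,2^{2p}\mathcal Q(a),\qquad\text{and}\qquad\mathcal Q(a+p)\le C\mathcal Q(a)\quad\text{if }\beta_a>2^p.
\end{equation}
Put $b:=b(a)$ and $b':=b(a+p)$. As $|\beta_{a+p}-\beta_a|\le2C_0p$, we have $b-b'=p+O(\log p)$, and so $0\le b-b'\le2p$. For $I''\in\cD_{b'}$, we have
\begin{equation}\label{eq_rec}
F_{I''}=\sum_{I'\in\cD_b,\ I'\subset I''}G_{I'}F_{I'},\qquad G_{I'}(x):=e^{i(\Phi(x,y_{I'})-\Phi(x,y_{I''}))}.
\end{equation}
By \eqref{eq_flat}, $\|G_{I'}\|_{I_1}\ll1$ for $I_1\in\cD_{a+p}$. The first bound in \eqref{eq_step} follows by the Cauchy--Schwarz inequality.

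Now assume $\beta_a>2^p$. Then $\beta_{a+p}\asymp\beta_a$ and $b-b'=p+O(1)$. Since $b'=n-a+O(\log\beta_a)$, we also have $|\kappa_{a,b'}|\asymp\beta_a$. Fix $I\in\cD_a$ and apply \eqref{eq_box} to $I\times I''$. The error term is $O(u^{3/4})$, because $|\lambda|2^{-a-b'}\asymp2^p/\beta_a\le1$. On $I$, we can thus write
\[
G_{I'}(x)=e^{i\omega_{I'}x/|I|}\,\widetilde G_{I'}(x),\qquad\|\widetilde G_{I'}\|_I\ll1,\qquad\omega_{I'}:=\theta|\lambda|\kappa_{a,b'}|I|\,(y_{I'}-y_{I''}).
\]
The factor in front of $y_{I'}-y_{I''}$ is independent of $I'$ and has absolute value $\asymp2^b$. So the $\omega_{I'}$ are $O(2^p)$, and $O(1)$ of them lie in any unit interval. We apply Lemma \ref{lem_orth} to \eqref{eq_rec}, with $P=2^p$ and with the functions $\widetilde G_{I'}F_{I'}$. Summation over $I$ and $I''$ gives the second bound in \eqref{eq_step}.

In the last step, we fix $p$ so large that also $C^{1/p}\le2^\eps$. As $(x_0,y_0)$ is regular, there is a residue class modulo $p$ containing at most $\eps L/p$ indices with $\beta_a\le2^p$. Let $a_0$ and $a_1$ be its smallest and largest members in $[\eps L,n-\eps L]$. Iterating \eqref{eq_step}, we get
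\[
\mathcal Q(a_1)\le C^{L/p}\,2^{2\eps L}\,\mathcal Q(a_0)\le\Lambda^{3\eps}\mathcal Q(a_0).
\]
An interval of $\cD_b$ with $b\le L$ contains $O(\Lambda2^{-b})$ members of $\mathcal X$ or $\mathcal Y$. By \eqref{eq_flat} and the Cauchy--Schwarz inequality, we therefore have
\[
\mathcal Q(a_0)\ll\Lambda2^{-b(a_0)}\|f\|_2^2,\qquad\sum_{x\in\mathcal X}\Bigl|\sum_{y\in\mathcal Y}f(y)e^{i\Phi(x,y)}\Bigr|^2\ll\Lambda2^{b(a_1)}\mathcal Q(a_1).
\]
Since $2^{b(a_1)-b(a_0)}\ll L\,2^{a_0-a_1}\ll L\Lambda^{2\eps}/|\lambda|$, the square of the operator norm is $\ll L\Lambda^{2+5\eps}/|\lambda|$.
\end{proof}

For the rest of the article, regularity refers to this value of $p$.

\section{An incidence estimate}

In this section, we show that products with one factor in a sparse set account for few of the orbit points in an annulus of width $X^{-1/3}$. This holds for every $\tau\in U$, without averaging.

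\begin{proposition}\label{prop_inc}
Let $0<\vartheta\le1$, and let $\mathcal A$ be a set of $O(\vartheta\Lambda^4)$ elements $\alpha\in\Gamma$ with $\|\alpha\|^2\asymp\Lambda^4$. Let $\mathcal B$ be a set of elements $\beta\in\Gamma$ with $\|\beta\|^2\asymp\Lambda^3$. For $R=\log X+O(1)$, we have
\[
\#\bigl\{(\alpha,\beta)\in\mathcal A\times\mathcal B\bigm||\ell_{\alpha\beta}-R|\le X^{-1/3}\bigr\}\ll X^{2/3}\bigl(\vartheta^{1/2}+X^{-1/21}\bigr)\log X.
\]
The same bound holds with $\beta\alpha$ in place of $\alpha\beta$.
\end{proposition}

\begin{proof}
The last assertion follows from the first by taking inverses and interchanging $z$ and $w$. Put $T:=X^{1/3}$, $Y:=\Lambda^4$, and $Y':=\Lambda^3$. Let $P_\alpha\in\R^2$ be the pair of coordinates of $\alpha^{-1}z$. If $\beta w$ has coordinates $(r,y)$, let $Q_\beta:=(R-r,y)$. For $1/T\le\rho\le1$, let $\nu_{\mathcal A}(\rho)$ be the number of $(\alpha,\alpha')\in\mathcal A^2$ with $|P_\alpha-P_{\alpha'}|\le\rho$, and define $\nu_{\mathcal B}(\rho)$ in the same way. We claim that
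\begin{equation}\label{eq_pair}
\nu_{\mathcal A}(\rho)\ll\vartheta Y+Y^2\rho^2,\qquad\nu_{\mathcal B}(\rho)\ll Y'+Y'^2\rho^2.
\end{equation}

For a pair counted by $\nu_{\mathcal A}(\rho)$, put $\gamma:=\alpha\alpha'^{-1}$ and $2h:=\dhyp(z,\gamma z)=\dhyp(\alpha^{-1}z,\alpha'^{-1}z)$. By \eqref{eq_cos}, we have $e^h\ll Y\rho$. There are $O(\vartheta Y)$ pairs with $h\le1$. Now fix $\gamma$ with $h>1$, and let $(s,\phi)$ be polar coordinates of $\alpha i$ about the midpoint of the segment from $z$ to $\gamma z$, with $\phi$ measured from this segment. The distances from $\alpha i$ to $z$ and to $\gamma z$ are $\log Y+O(1)$, and they differ by at most $\rho$. Their hyperbolic cosines are
\[
\cosh s\cosh h\pm\sinh s\sinh h\cos\phi.
\]
Hence $e^s\asymp Ye^{-h}$ and $\tanh(s)\cos\phi\ll\rho$. By \eqref{eq_count}, there are $O(1+\rho Ye^{-h})$ possibilities for $\alpha$. Further, there are $O(e^{2h})$ elements $\gamma$ for which $h$ lies in a given unit interval. Summation over $e^h\ll Y\rho$ gives the first bound in \eqref{eq_pair}. The second is proved in the same way, using $\#\mathcal B\ll Y'$.

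If $|\ell_{\alpha\beta}-R|\le1/T$, then \eqref{eq_cos} shows that $P_\alpha-Q_\beta$ lies within $O(1/T)$ of a fixed compact part of the curve
\[
\{(-\log\sin^2u,\,u)\mid0<|u|<\pi\}.
\]
Let $\sigma$ be arc length on this curve, multiplied by a smooth, compactly supported, non-negative function which equals $1$ near that part. The curvature does not vanish, so $\widehat\sigma(\zeta)\ll(1+|\zeta|)^{-1/2}$. Let $\varphi$ be a positive Schwartz function on $\R^2$ whose Fourier transform is supported in the unit disc. Then $T\int\varphi(T(x-x'))\,d\sigma(x')\gg1$ at the points $x=P_\alpha-Q_\beta$ in question. By Fourier inversion, their number is
\[
\ll\frac1T\int_{|\zeta|\le T}\Bigl|\sum_\alpha e^{i\zeta\cdot P_\alpha}\Bigr|\,\Bigl|\sum_\beta e^{i\zeta\cdot Q_\beta}\Bigr|\,\frac{d\zeta}{(1+|\zeta|)^{1/2}}.
\]
Inserting the weight $\varphi(\rho\zeta)$, we see that $\int_{|\zeta|\le2/\rho}|\sum_\alpha e^{i\zeta\cdot P_\alpha}|^2d\zeta\ll\rho^{-2}\nu_{\mathcal A}(\rho)$, and likewise for $\mathcal B$. After a dyadic decomposition, the count is thus
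\[
\ll\log X\max_{1/T\le\rho\le1}T^{-1}\rho^{-3/2}\,\nu_{\mathcal A}(\rho)^{1/2}\nu_{\mathcal B}(\rho)^{1/2}.
\]
By \eqref{eq_pair} and the trivial bound $\nu_{\mathcal A}(\rho)\ll\vartheta^2Y^2$, we have
\[
\nu_{\mathcal A}(\rho)^{1/2}\ll(\vartheta Y)^{1/2}+Y\min(\rho,\vartheta),\qquad\nu_{\mathcal B}(\rho)^{1/2}\ll Y'^{1/2}+Y'\rho.
\]
We multiply out and use $\min(\rho,\vartheta)\le(\rho\vartheta)^{1/2}$ in the last of the four terms. The maximum is then
\[
\ll(\vartheta TX)^{1/2}+T^{-1/2}Y^{1/2}Y'+T^{-1/2}YY'^{1/2}+\vartheta^{1/2}X/T\ll\vartheta^{1/2}X^{2/3}+X^{13/21}.\qedhere
\]
\end{proof}

\section{Moments over Teichm\"uller space}

In this section, we turn Proposition \ref{prop_osc} into a mean value estimate. We assume $d\ge48$ and put $k:=\lfloor d/6\rfloor$. We fix $z,w\in\cK$ and a ball $\mathfrak B$ of radius $X^{-1/6}$ whose double lies in $U$. All objects from sections 3 and 4 are formed at the centre $\tau_0$ of $\mathfrak B$.

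For each $\gamma$ with $|\ell_\gamma(\tau_0)-\log X|\le4$, we fix a factorization \eqref{eq_seven}. The \emph{type} of $\gamma$ is the list of the classes of the twelve angles $x_j,y_j$ in \eqref{eq_mu}. There are $O(\Lambda^{12\eps})$ types. We call $\gamma$ \emph{good} if, for each $j$, the product of the classes of $x_j$ and $y_j$ contains a regular pair. Otherwise we call it \emph{bad}. Note that this depends only on the type.

\begin{proposition}\label{prop_mom}
For $|t|\ge X^{1/3-1/100}$, we have
\[
\frac1{|\mathfrak B|}\int_{\mathfrak B}\Bigl|\sum_{\gamma\ \mathrm{good}}e^{it\ell_\gamma(\tau)}\Bigr|^{2k}d\tau\ll X^{8k/7+9k\eps}.
\]
\end{proposition}

\begin{proof}
At the cost of a factor $\Lambda^{24k\eps}$, we may restrict the sum to the type of a single good element. We majorize $\mathfrak B$ by a smooth bump function supported on its double, and we expand the power. Each $2k$-tuple of elements gives an oscillatory integral with phase $tf$, where
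\[
f=\ell_{\gamma^{(1)}}+\dots+\ell_{\gamma^{(k)}}-\ell_{\gamma^{(k+1)}}-\dots-\ell_{\gamma^{(2k)}}.
\]
Suppose that $G:=|\nabla f(\tau_0)|\ge\Lambda^{-1}$. By Lemma \ref{lem_der}, the function $u\mapsto X^{1/6}G^{-1}f(\tau_0+X^{-1/6}u)$ has gradient of length $1+o(1)$ and bounded higher derivatives on $|u|\le2$. In the phase, it is multiplied by $tGX^{-1/6}$, whose absolute value is at least $X^{1/42-1/100}$. Repeated integration by parts shows that all such tuples together contribute $O(1)$. Each of the remaining tuples contributes $O(1)$, and so it suffices to count the tuples with $|\nabla f(\tau_0)|<\Lambda^{-1}$.

Let $\mathcal B_j$ be the set of $j$-th factors of the elements of our type, and let $\mathcal B:=\mathcal B_1\times\dots\times\mathcal B_7$. The angle $x_j$ depends only on $\gamma_j$, and $y_j$ depends only on $\gamma_{j+1}$. On all of $\mathcal B$, these angles therefore lie in the classes prescribed by the type. By Lemma \ref{lem_grad} and the choice of $K$, we have $|\sin(y-x)|\ge c_1/2$ on each of the six products of classes. By \eqref{eq_mu}, we can write
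\[
\Theta(\lambda):=\sum_{\mathbf b\in\mathcal B}e^{i\lambda\cdot\mu(\mathbf b)}=\mathbf 1^t\,D_1A_1D_2A_2\cdots A_6D_7\,\mathbf 1,
\]
where $\mathbf 1$ denotes a vector of ones, the $D_j$ are diagonal unitary matrices, and $A_j$ is the $\mathcal B_j\times\mathcal B_{j+1}$ matrix with entries $e^{i\lambda\cdot J(x_j,y_j)}$. By \eqref{eq_count}, each $\mathcal B_j$ has $O(\Lambda)$ elements, and the angles satisfy the spacing hypothesis of Proposition \ref{prop_osc}. Hence
\[
\Theta(\lambda)\ll X\Lambda^{18\eps}(1+|\lambda|)^{-3}\qquad(|\lambda|\le\Lambda).
\]

By Lemma \ref{lem_grad}, the tuples to be counted give distinct solutions in $\mathcal B^{2k}$ of
\[
|\mu(\mathbf b_1)+\dots+\mu(\mathbf b_k)-\mu(\mathbf b_{k+1})-\dots-\mu(\mathbf b_{2k})|\le H,
\]
where $H\asymp\Lambda^{-1}\log X$. We majorize this condition by a positive function whose Fourier transform is supported in $|\lambda|\le1/H$. Since $6k\le d$, the number of solutions is
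\[
\ll H^d\int_{|\lambda|\le\Lambda}|\Theta(\lambda)|^{2k}\,d\lambda\ll X^{2k}\Lambda^{-6k+36k\eps}(\log X)^{d+1}.
\]
As $X^{2k}\Lambda^{-6k}=X^{8k/7}$ and $60/7<9$, the proposition follows.
\end{proof}

\section{The power saving}

In this section, we combine the preceding estimates to prove \eqref{eq_main}.

\begin{theorem}\label{thm_main}
Let $\mathcal T$ be the Teichm\"uller space of a cocompact Fuchsian group, and suppose that $d=\dim_\R\mathcal T\ge48$. There is a subset of $\mathcal T$ of Hausdorff dimension at most $d-\frac47(\lfloor d/6\rfloor-7)$, and hence of measure zero, with the following property. For every group $\Gamma\in\mathcal T$ outside this subset, there are $\delta>0$ and $C>0$ such that
\[
|N(X;z,w)-M(X;z,w)|\le C\,X^{2/3-\delta}\qquad\text{for all }X\ge2\text{ and all }z,w\in\HH.
\]
\end{theorem}

\begin{proof}
It suffices to consider $\tau\in U'$ and $z,w\in\cK$. Fix $\eps>0$, let $c_2$ be as in Lemma \ref{lem_irr}, and put $\eta:=\min(\eps,c_2/50,1/100)$. Let $X=e^n$ with a large integer $n$, and set
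\[
T_0:=X^{1/3-\eta},\qquad T_1:=X^{1/3+\eta}.
\]
We choose Schwartz functions $\varphi$ and $\phi$ on $\R$ such that $\varphi\ge0$, $\int\varphi=1$, $\widehat\varphi$ is supported in $[-1,1]$, and $\widehat\phi=1$ on $[-1,1]$. We define
\[
\varphi_1(x):=T_1\varphi(T_1x),\qquad\varphi_0:=\varphi_1*\bigl(T_0\,\phi(T_0\,\cdot)\bigr),\qquad F(x):=\int_{-\infty}^x(\varphi_1-\varphi_0).
\]
Then $\widehat F$ is supported in $T_0\le|t|\le T_1$, where it is $O(1/|t|)$. For every $A>0$, we have
\begin{equation}\label{eq_F}
|F(x)|+T_1^{-1}|F'(x)|\ll_A(1+T_0|x|)^{-A}.
\end{equation}
For $|R-n|\le1$, we study the sum
\[
\Sigma(\tau,z,w,R):=\sum_{\gamma:\ |\ell_\gamma-n|\le2}F(R-\ell_\gamma).
\]
By \eqref{eq_F}, adding or removing $O(X)$ terms with $|\ell_\gamma-R|\ge1/2$ changes this sum by $O(1)$.

In the first step, we fix $z$ and $w$. Let $\mathfrak B$ be a ball as in section 6, and let $\tau\in\mathfrak B$. By Lemma \ref{lem_der}, $\Sigma$ equals the sum of $F(R-\ell_\gamma(\tau))$ over all good and all bad elements, up to $O(1)$. By the same lemma, \eqref{eq_seven} remains valid at $\tau$.

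If $\gamma$ is bad, then one of its pairs $(x_j,y_j)$ is irregular. By Lemma \ref{lem_irr} and \eqref{eq_count}, this leaves $O(\Lambda^{2-c_2})$ possibilities for $(\gamma_j,\gamma_{j+1})$. Hence $\gamma_1\gamma_2\gamma_3\gamma_4$ (if $j\le3$) or $\gamma_4\gamma_5\gamma_6\gamma_7$ (if $j\ge4$) lies in a set of $O(\Lambda^{4-c_2})$ elements. We apply Proposition \ref{prop_inc} at $\tau$, with $\vartheta=\Lambda^{-c_2}$, to consecutive intervals of length $X^{-1/3}$. In view of \eqref{eq_F}, this gives
\[
\sum_{\gamma\ \mathrm{bad}}|F(R-\ell_\gamma)|\ll X^{2/3+\eta}\bigl(X^{-c_2/14}+X^{-1/21}\bigr)\log X\ll X^{2/3-\eta}.
\]
By Fourier inversion, the sum over the good elements is
\[
\ll\int_{T_0}^{T_1}\Bigl|\sum_{\gamma\ \mathrm{good}}e^{it\ell_\gamma(\tau)}\Bigr|\,\frac{dt}t,
\]
which is independent of $R$. By Proposition \ref{prop_mom} and the inequalities of Minkowski and Chebyshev, the proportion of $\tau\in\mathfrak B$ for which this integral exceeds $X^{2/3-\eta}$ is
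\[
\ll X^{8k/7+9k\eps-4k/3+2k\eta}(\log X)^{2k}\ll X^{-4k/21+12k\eps}.
\]
We cover a fixed neighbourhood of $U'$ by such balls, with bounded overlap. In this neighbourhood, we then have
\begin{equation}\label{eq_Sigma}
\sup_{|R-n|\le1}|\Sigma(\tau,z,w,R)|\ll X^{2/3-\eta}
\end{equation}
for all $\tau$ outside a set $\mathcal Z(z,w)$ of measure $O(X^{-4k/21+12k\eps})$.

In the second step, we let $z$ and $w$ vary. Put $\Delta:=X^{-1/3-4\eta}$. If $\tau$, $z$, and $w$ move by $O(\Delta)$, then $\ell_\gamma$ changes by $O(\Delta\log X)$. By \eqref{eq_F} and Proposition \ref{prop_inc} with $\vartheta=1$, the sum $\Sigma$ then changes by
\[
\ll T_1\Delta\,X^{2/3+\eta}(\log X)^2\ll X^{2/3-\eta}.
\]
Let $\mathcal Z$ be the union of the sets $\mathcal Z(z,w)$, where $(z,w)$ runs through a $\Delta$-dense set of $O(\Delta^{-4})$ pairs in $\cK^2$. We divide $\R^d$ into cubes of side $\Delta$, and we call a cube meeting $U'$ \emph{exceptional} if it is contained in $\mathcal Z$. If $\tau\in U'$ lies in a cube which is not exceptional, then \eqref{eq_Sigma} holds for all $z,w\in\cK$. The number of exceptional cubes is
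\[
\ll\Delta^{-d-4}X^{-4k/21+12k\eps}=\Delta^{-(d+4-4k/7+O_d(\eps))}.
\]
Since $\Delta$ decreases geometrically with $n$, the set $\mathcal T_\eps$ of $\tau\in U'$ which lie in an exceptional cube for infinitely many $n$ has Hausdorff dimension at most $d-\frac47(k-7)+O_d(\eps)$.

In the third step, we fix $\tau\in U'\setminus\mathcal T_\eps$, and we allow constants to depend on $\tau$. For large $n$, the bound \eqref{eq_Sigma} holds for all $z$ and $w$. Let $\chi\colon\R\to[0,1]$ be smooth, supported in $[-3,3]$, and equal to $1$ on $[-2,2]$. Put
\[
\mathcal N(R):=\chi(R-n)N(e^R;z,w),\qquad\mathcal M(R):=\chi(R-n)M(e^R;z,w).
\]
For $|R-n|\le1$, we have $(\mathcal N*F')(R)=\Sigma+O(1)$ by \eqref{eq_F}. Further, $\mathcal M*F'\ll1$, because every derivative of $\mathcal M$ is $O(X)$ and $\widehat F$ vanishes on $[-T_0,T_0]$. Lemma \ref{lem_spec} gives $(\mathcal N-\mathcal M)*\varphi_0\ll X^{1/2}T_0^{1/2}$. As $\varphi_1=\varphi_0+F'$, we obtain
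\[
\bigl((\mathcal N-\mathcal M)*\varphi_1\bigr)(R)\ll X^{2/3-\eta/2}\qquad(|R-n|\le1).
\]
Let $h:=X^{-1/3-\eta/2}$. The probability density $\varphi_1$ has mass $O(X^{-1})$ outside $[-h,h]$, and $N$ is non-decreasing. For $|R-n|\le1/2$, we therefore have
\[
(\mathcal N*\varphi_1)(R-h)-O(1)\le N(e^R;z,w)\le(\mathcal N*\varphi_1)(R+h)+O(1).
\]
Also, $(\mathcal M*\varphi_1)(R\pm h)=M(e^R;z,w)+O(Xh)$. It follows that $E(e^R;z,w)\ll X^{2/3-\eta/2}$, uniformly in $z$ and $w$. This is the asserted bound with $\delta=\eta/2$.

The set of $\tau\in U'$ which admit no $\delta>0$ is thus contained in $\mathcal T_\eps$ for every small $\eps>0$. Letting $\eps\to0$, we see that its Hausdorff dimension is at most $d-\frac47(k-7)$.
\end{proof}

For these groups, the elliptic Eisenstein series can be computed from its partial sums on and to the left of the line $\Re(s)=2/3$.

\begin{corollary}
Let $\Gamma$ and $\delta$ be as in Theorem \ref{thm_main}, let $w\in\HH$, and let $z\notin\Gamma w$. Let $\Re(s)>2/3-\delta$, with $s$ different from all $s_j\in(1/2,1]$. Then
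\begin{multline*}
\mathcal E^{\mathrm{ell}}_w(z,s)=\sum_{\substack{\gamma\in\Gamma_w\backslash\Gamma\\2\cosh\dhyp(w,\gamma z)\le X}}\sinh\bigl(\dhyp(w,\gamma z)\bigr)^{-s}\\
+\frac{2^s\sqrt\pi}{n_w}\sum_{1/2<s_j\le1}\frac{\Gamma(s_j-\frac12)}{\Gamma(s_j)}\,\psi_j(z)\psi_j(w)\,\frac{X^{s_j-s}}{s-s_j}+O\bigl(X^{2/3-\delta-\Re(s)}\bigr)
\end{multline*}
as $X\to\infty$, locally uniformly in $s$.
\end{corollary}

\begin{proof}
The first sum equals $n_w^{-1}\int_{x_0}^X(x^2/4-1)^{-s/2}\,dN(x;w,z)$ for $x_0>2$ close to $2$. We write $N=M+E$. In the integral against $dM$, we use $(x^2/4-1)^{-s/2}=2^sx^{-s}(1+O(x^{-2}))$. In the integral against $dE$, we integrate by parts and apply Theorem \ref{thm_main}. This shows that the two sums together converge, at the stated rate, to a meromorphic function on $\Re(s)>2/3-\delta$. For $\Re(s)>1$, the limit is $\mathcal E^{\mathrm{ell}}_w(z,s)$.
\end{proof}

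\end{document}
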